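\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\begin{document}
\title{On the number of integer matrices with repeated eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq 3$, the number of $n\times n$ integer matrices of norm at most $H$ with a repeated eigenvalue is $c_nH^{n^2-2n+2}(\log H)^2+O(H^{n^2-2n+2}\log H)$, with an explicit constant $c_n>0$. The same formula counts the matrices that are not diagonalizable. This settles a problem studied by Hetzel, Liew and Morrison and by Ostafe and Shparlinski. We also find the limit law of the heights of the eigenvectors that belong to the repeated eigenvalue.
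\end{abstract}
\maketitle

\section{Introduction}
This paper is about the integer points of the \emph{discriminant hypersurface}
$$\Delta=\{A\in M_n(\R):\disc(A)=0\},$$
where $\disc(A)$ is the discriminant of the characteristic polynomial of $A$. We fix $n\geq3$ and a norm $\|\cdot\|$ on $M_n(\R)$ with $\|A^T\|=\|A\|$, for instance the largest absolute value of an entry. For $H\geq 3$ we put
\begin{align*}
R_n(H)&=\#\{A\in M_n(\Z)\cap\Delta:\|A\|\leq H\},\\
N_n(H)&=\#\{A\in M_n(\Z):\|A\|\leq H,\ A\text{ is not diagonalizable over }\mathbb C\}.
\end{align*}
Clearly $N_n(H)\leq R_n(H)$. We determine both numbers asymptotically (Theorem \ref{thm:main}), describe the eigenvectors of a typical matrix that they count (Theorem \ref{thm:law}), and bound the number of integer points on the other level sets of the discriminant (Theorem \ref{thm:disc}).

We call $A\in M_n(\Z)\cap \Delta$ \emph{ordinary} if it has only one repeated eigenvalue, and this eigenvalue has algebraic multiplicity two and geometric multiplicity one. The repeated eigenvalue of an ordinary matrix is Galois invariant, hence an integer. The other integer points of $\Delta$ are called \emph{exceptional}. Throughout,
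$$m=n-2,\qquad r=n^2-2n+2=(m+1)^2+1.$$
Implied constants depend only on $n$, on the norm and, where it appears, on $\eps>0$.

\subsection{The number of integer matrices with repeated eigenvalues}
Let $V_0\subset M_n(\R)$ be the $r$-dimensional space of the matrices
\begin{equation}\label{eq:V0}
\begin{pmatrix}\lambda&z&*\\0&\lambda&*\\0&0&*\end{pmatrix},
\end{equation}
with diagonal blocks of sizes $1,1,m$. Let $v_n$ be the average, over $O\in O(n)$, of the $r$-dimensional volume of $\{A\in OV_0O^T:\|A\|\leq1\}$. Volumes refer to the Frobenius inner product, and $|S^{j}|$ is the volume of the $j$-dimensional unit sphere. Our main result is the following.

\begin{thm}[Integer points on the discriminant]\label{thm:main}
For every $n\geq3$,
$$R_n(H)=c_n\,H^{n^2-2n+2}(\log H)^2+O\big(H^{n^2-2n+2}\log H\big),$$
where
$$c_n=\frac{n(n-2)}{8\sqrt2}\cdot\frac{|S^{n-1}|\,|S^{n-2}|}{\zeta(n)\,\zeta(n-1)}\cdot v_n .$$
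The same formula holds for $N_n(H)$.
\end{thm}

\begin{rem}
Hetzel, Liew and Morrison \cite{HLM} proved that a random integer matrix is diagonalizable with probability tending to one. Their argument gives $R_n(H)\ll H^{n^2-1}$. Ostafe and Shparlinski \cite[Theorem 1.1]{OS} showed that
$$H^{(n^2+n-2)/2}\ll N_n(H)\leq R_n(H)\ll H^{n^2-\Delta_n}\log H,\qquad \Delta_n\sim\sqrt{2n}.$$
They conjectured that $R_n(H)\leq H^{n^2-2n+2+o(1)}$ \cite[(1.2)]{OS}, proved this for $n=2$, and deduced it in general from a conjecture of Habegger, Ostafe and Shparlinski \cite{HOS} on matrices with a given characteristic polynomial. For recent work on the latter conjecture see Browning, Gundlach and Sawin \cite{BGS} and, for cubic polynomials, Habegger \cite{Hab}. Theorem \ref{thm:main} shows that the conjectured exponent is the true one, and it supplies the logarithmic factor and the constant.

The functions $R_n$ and $N_n$ are also the subject of the very recent preprint \cite{Stat}. We have seen only its abstract and the start of its introduction. The abstract announces new results on $N_n(H)$ and asymptotic formulas for related problems on $2\times2$ matrices.
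\end{rem}

\begin{rem}
When the characteristic polynomial is \emph{fixed}, asymptotic formulas go back to Eskin, Mozes and Shah \cite{EMS}. Luo, Song and Zeng \cite{LSZ} treat fixed polynomials with repeated roots by means of invariant flags. In Theorem \ref{thm:main} the polynomial ranges over a set that grows like a power of $H$, so formulas for a fixed polynomial cannot simply be added up.
\end{rem}

\begin{example}
If the entries of $A$ are independent and uniform in $[-H,H]\cap\Z$, then $A$ fails to be diagonalizable with probability asymptotic to $2^{-n^2}c_n(\log H)^2/H^{2n-2}$, where $c_n$ refers to the maximum norm. For the Frobenius norm, $v_n$ is the volume of the $r$-dimensional unit ball, and for instance
$$R_3(H)\sim\frac{24\sqrt2\,\pi^2}{5\,\zeta(3)}\,H^5(\log H)^2 .$$
\end{example}

\subsection{The heights of the eigenvectors}
The repeated eigenvalue of an ordinary matrix $A$ has a primitive integer right eigenvector $x$ and a primitive integer left eigenvector $y$, both unique up to sign. Let $X(A)$ and $Y(A)$ be their Euclidean lengths. The next theorem explains the two logarithms in Theorem \ref{thm:main}.

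\begin{thm}[The pentagon law]\label{thm:law}
Let $A$ be uniformly distributed among the ordinary matrices with $\|A\|\leq H$. As $H\to\infty$, the point $(\log X(A),\log Y(A))/\log H$ converges in distribution to the uniform measure on the pentagon
$$\{(a,b)\in\R^2:\ a,b\geq0,\quad a+b\leq n-1,\quad |a-b|\leq n-2\}.$$
\end{thm}

The area of this pentagon is $n(n-2)/2$, which accounts for the factor $n(n-2)$ in $c_n$.

\subsection{Exceptional matrices and prescribed discriminants}
The proof of Theorem \ref{thm:main} counts ordinary matrices. It is completed by the following estimate, proved in Section \ref{sec:exc}.

\begin{thm}[Exceptional matrices are rare]\label{thm:exc}
The number of exceptional matrices with $\|A\|\leq H$ is $O(H^{n^2-2n+1+\eps})$.
\end{thm}

The tools of Section \ref{sec:exc} also apply to nonzero discriminants, for which \cite[Theorem 1.2]{OS} gives the exponent $n^2-2$.

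\begin{thm}[Prescribed discriminant]\label{thm:disc}
Uniformly in $D\in\Z$, the number of $A\in M_n(\Z)$ with $\|A\|\leq H$ and $\disc(A)=D$ is $O(H^{n^2-2n+2+\eps})$.
\end{thm}

\begin{rem}
We write $\Delta$ as a union of linear spaces, indexed by flags consisting of a line in a plane, and count lattice points in each space. Katznelson \cite{Kat} counted matrices of given rank in a similar way. The lattices that are too skewed for a direct count are handled by averaging over a compact set of conjugations and unfolding. This device is taken from Duke, Rudnick and Sarnak \cite{DRS} and Bhargava \cite{Bha}. The normal form for Hessenberg matrices in Section \ref{sec:exc} is due to Kostant \cite{Kos}. Lemma \ref{lem:flags} is a variant of the counts of sublattices and flags in \cite{Sch,FMT,Thu}. We prove all of these in the form in which we use them.
\end{rem}

\section{Counting points on the discriminant}\label{sec:count}
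In this section we prove Theorems \ref{thm:main} and \ref{thm:law}, assuming Theorem \ref{thm:exc} and a count of flags that we postpone to Section \ref{sec:flags}. We write $|\cdot|$ for Euclidean and Frobenius norms. The letter $\eta$ denotes a positive constant that depends only on $n$ and may change from line to line.

\subsection{Lattices}
We use the following standard consequences of reduction theory, see \cite{Cas}. Let $\Lambda$ be a Euclidean lattice of rank $\nu\leq n^2$ that contains $\nu$ independent vectors of length at most $\rho$. Then $\Lambda$ has a \emph{reduced} basis, that is, one with $|b_1|\leq\dots\leq|b_\nu|\ll\rho$ and $\prod|b_i|\asymp\covol\Lambda$. In this basis a vector of length at most $T$ has coordinates $O(T/|b_i|)$. Hence, for $T\gg\rho$:
\begin{enumerate}
\item[(L1)] $\Lambda$ has $O(T^\nu/\covol\Lambda)$ vectors of length at most $T$.
\item[(L2)] Only $O(\rho T^{\nu-1}/\covol\Lambda)$ of them are zeros of a given nonzero polynomial of bounded degree on the span of $\Lambda$.
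\item[(L3)] A symmetric convex body in the span of $\Lambda$, with inradius and circumradius $\asymp T$ and volume $v$, contains $(1+O(\rho/T))\,v/\covol\Lambda$ lattice points.
\end{enumerate}
These statements also hold if $\Lambda$ has a basis with Gram--Schmidt lengths at most $\rho$, because such a basis can be size-reduced to one of lengths $O(\rho)$.

\subsection{Averaging over conjugations}
Let $G=\{g\in M_n(\R):|\det g|=1\}$ and $\Gamma=GL_n(\Z)$. Let $U$ be the group of real upper unitriangular matrices and $U_\Z=U\cap\Gamma$. The Haar measure $du$ on $U$ is the Lebesgue measure in the entries.

For $g\in G$ let $d_1(g),\dots,d_n(g)$ be the Gram--Schmidt lengths of the columns of $g$. They depend only on $gU$. The product $d_1\cdots d_j$ is the volume spanned by the first $j$ columns. For $g\in\Gamma$ it is at least $1$, and it equals $1$ when $j=n$. We say that $\gamma\in\Gamma$ has \emph{type} $t=(t_1,\dots,t_n)$ if $t_i/2\leq d_i(\gamma)\leq2t_i$ for all $i$, and we put $\delta(t)=\prod_{i<j}t_i/t_j$.

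\begin{lemma}\label{lem:avg}
Let $\cM\subset M_n(\Z)$ be stable under conjugation by $U_\Z$. The number of pairs $(\gamma U_\Z,A)$ such that $\gamma\in\Gamma$ has type $t$, $\gamma^{-1}A\gamma\in\cM$ and $\|A\|\leq H$ is
$$\ll\ \delta(t)\int_{U/U_\Z}\#\{M\in\cM:uMu^{-1}\in\cQ\}\,du .$$
Here $\cQ=\{Z\in M_n(\R):|Z_{ij}|\leq CHt_j/t_i\text{ for all }i,j\}$, and $C$ depends only on $n$ and the norm.
\end{lemma}
\begin{proof}
Fix a compact neighbourhood $\Omega$ of the identity in $G$ with $\Omega^{-1}\Omega\cap\Gamma=\{1\}$, and a large constant $C_1$. If $C_1^{-1}\leq d_i(g)/t_i\leq C_1$ for all $i$, let $F(g)$ be the number of $M\in\cM$ with $|gMg^{-1}|\leq C_1H$. Otherwise let $F(g)=0$. Then $F$ is a function on $G/U_\Z$.

Let $(\gamma U_\Z,A)$ be one of the pairs, let $M=\gamma^{-1}A\gamma$, and let $g=\omega\gamma$ with $\omega\in\Omega$. Then $d_i(g)\asymp d_i(\gamma)$ and $gMg^{-1}=\omega A\omega^{-1}$, so $M$ is counted by $F(g)$. The sets $\Omega\gamma$, one for each coset $\gamma U_\Z$, embed disjointly in $G/U_\Z$, and they all have the same measure. So the number of pairs is $\ll\int_{G/U_\Z}F$.

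Now write $g=\kappa\,d\,u$ with $\kappa\in O(n)$, $d=\mathrm{diag}(d_i(g))$ and $u\in U$. The Haar measure of $G$ is $\delta(d)$ times the product of the Haar measures of the three factors \cite[Proposition 8.43]{Kna}. On the support of $F$ the matrix $d$ lies in a set of bounded measure, and $\delta(d)\asymp\delta(t)$. Finally, $|gMg^{-1}|$ is the norm of the matrix with entries $(uMu^{-1})_{ij}\,d_i/d_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
A \emph{Jordan pair} is a pair $(A,\lambda)\in M_n(\Z)\times\Z$ such that $\|A\|\leq H$ and $\lambda$ is an eigenvalue of $A$ of algebraic multiplicity two and geometric multiplicity one. An ordinary matrix of norm at most $H$ occurs in exactly one Jordan pair, and it is not diagonalizable. No matrix occurs in more than $n/2$ pairs. By Theorem \ref{thm:exc}, both $R_n(H)$ and $N_n(H)$ differ from the number of Jordan pairs by $O(H^{r-1+\eps})$. So it suffices to count Jordan pairs.

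A \emph{flag} $(x,K)$ consists of a primitive sublattice $K\subset\Z^n$ of rank two and a primitive vector $x\in K$, taken up to sign. We write $X=|x|$ and $k=\covol K$. For each flag we fix $\gamma\in\Gamma$ as follows. Its first column is $x$, its first two columns are a basis of $K$, and its other columns project to a Korkine--Zolotarev reduced basis of the projection of $\Z^n$ to $K^\perp$. With $d_i=d_i(\gamma)$ we then have
$$d_1=X,\qquad d_2=k/X,\qquad d_3\cdots d_n=1/k,\qquad d_{i+1}\geq\tfrac{\sqrt3}{2}\,d_i\quad(3\leq i<n).$$
We call $s=d_n/d_3\gg1$ the \emph{skewness} of the flag. Since $d_n\leq1$, we have $d_i\ll1$ for $i\geq3$. Hence $d_3\gg1/k$ and $s\ll k$.

Let $(A,\lambda)$ be a Jordan pair and put $N=A-\lambda I$. Then $|\lambda|\ll H$ and $\|N\|\ll H$. The \emph{flag of the pair} is given by $\ker N=\R x$ and $K=\Z^n\cap\ker N^2$. In the basis $\gamma$,
\begin{equation}\label{eq:M}
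M=\gamma^{-1}N\gamma=\begin{pmatrix}J&P\\0&B\end{pmatrix},\qquad J=\begin{pmatrix}0&z\\0&0\end{pmatrix},\qquad z\neq0,\quad\det B\neq0,
\end{equation}
where $B$ is an $m\times m$ matrix. Let $q\in\Z^m$ be the second row of $P$, and let $e$ be the order of $q$ in the finite group $\Z^m/\Z^mB$. Let $y$ be a primitive integer vector with $y^TN=0$, and put $Y=|y|$.

\begin{lemma}\label{lem:ineq}
Every Jordan pair satisfies $X^2\ll Hk$ and $e\leq kY/X\ll H^m$.
\end{lemma}
\begin{proof}
The restriction of $N$ to the plane of $K$ has norm $|z|d_1/d_2\geq X^2/k$. This gives the first bound.

Write $y^T\gamma=(y_1,y_2,y')$. The equation $y^TN=0$ means that $y_1=0$ and $y_2q=-y'B$. Since $y$ is primitive and $B$ is invertible, $|y_2|=e$. As $y\perp x$, we get $e\leq Yd_2=kY/X$.

Finally, $N$ induces an injective map from $\Z^n/K$ to $(\Z^n\cap y^\perp)/\Z x$, of operator norm $O(H)$ for the quotient metrics. These lattices have rank $m$ and covolumes $1/k$ and $Y/X$. Hence $Y/X\ll H^m/k$.
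\end{proof}

We group flags dyadically. For $X_0,k_0\in\{1,2,4,\dots\}$, the \emph{cell} $(X_0,k_0)$ is the set of flags with $X_0\leq X<2X_0$ and $k_0\leq k<2k_0$. A Jordan pair belongs to the cell of its flag. The next lemma contains all the upper bounds that we need.

\begin{lemma}\label{lem:upper}
Let $S\geq1$ and $1\leq Z\leq H^m$. In parts {\rm(2)} and {\rm(3)} assume that $k_0\ll H^m$.
\begin{enumerate}
\item The cell $(X_0,k_0)$ contains $O(X_0^2k_0^{n-1})$ flags. Of these, $O(S^{-1/2}X_0^2k_0^{n-1})$ have skewness greater than $S$.
\item The cell contains $O(H^r)$ Jordan pairs. Of these, $O(H^r(S^{-1/2}+H^{-1/2}))$ have skewness greater than $S$.
\item The cell contains $O(H^rZ^{-\eta})$ Jordan pairs with $e\leq2H^m/Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The basis $\gamma$ of a flag in the cell has a type $t$ in which $t_1=X_0$, $t_2=k_0/X_0$, and $t_3,\dots,t_n$ are powers of two with
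$$t_i\ll t_j\quad(3\leq i<j),\qquad t_3\cdots t_n\asymp1/k_0,\qquad t_n/t_3\asymp s.$$
For $\sigma\geq2$ there are $O((\log\sigma)^m)$ such types with $t_n/t_3\leq\sigma$. Consequently
\begin{equation}\label{eq:types}
\sum_t t_3/t_n\ll1,\qquad\sum_{t:\ t_n/t_3\gg S}t_3/t_n\ll S^{-1/2}.
\end{equation}
Put $\delta'(t)=\prod_{3\leq i<j}t_i/t_j$. Then $\delta'(t)\ll t_3/t_n$ and $\delta(t)\asymp X_0^2k_0^{n-1}\delta'(t)$. Part (1) now follows from Lemma \ref{lem:avg} with $\cM=\{0\}$.

For the other two parts, let $1\leq E\leq\infty$ and let $\cM$ be the set of integer matrices of the form \eqref{eq:M} with $e\leq E$. It is stable under conjugation by $U_\Z$. We apply Lemma \ref{lem:avg} to $N$, with $H$ replaced by a constant multiple. A fundamental domain for $U/U_\Z$ consists of the products
$$u=\begin{pmatrix}u'&0\\0&u''\end{pmatrix}\begin{pmatrix}I&W\\0&I\end{pmatrix},$$
where $u'$ and $u''$ are unitriangular of sizes $2$ and $m$, and all free entries of $u',u'',W$ lie in $[0,1)$. We have
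$$uMu^{-1}=\begin{pmatrix}J&u'(P+\Phi(W))u''^{-1}\\0&u''Bu''^{-1}\end{pmatrix},\qquad\Phi(W)=WB-JW.$$

Fix $z,B,u',u''$. The linear map $\Phi$ has integer coefficients. It is invertible because $J$ and $B$ have no common eigenvalue. The admissible matrices $P$ form a union of cosets of $\Phi(\Z^{2\times m})$, since adding an element of this lattice changes $q$ by an element of $\Z^mB$. The density of this union in $\Z^{2\times m}$ is the proportion $p_E(B)$ of elements of order at most $E$ in $\Z^m/\Z^mB$. Therefore, for every integrable function $\phi$,
$$\int_{[0,1)^{2\times m}}\ \sum_{P\text{ admissible}}\phi(P+\Phi(W))\,dW=p_E(B)\int_{\R^{2\times m}}\phi .$$
Multiplication by $u'$ and $u''^{-1}$ preserves volume. So the upper right block contributes a factor $\ll p_E(B)\prod_{i\leq2<j}Ht_j/t_i$. Since $z\neq0$, there are $O(Ht_2/t_1)$ choices of $z$. Each $N$ comes from $O(H)$ Jordan pairs. Altogether, the number of Jordan pairs of type $t$ with $e\leq E$ is
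\begin{equation}\label{eq:unfolded}
\ll\ H^{2m+2}\,\delta'(t)\,\max_{u''}\sum_Bp_E(B).
\end{equation}
The sum is over the invertible integer matrices $B=(B_{ij})_{3\leq i,j\leq n}$ that satisfy $|(u''Bu''^{-1})_{ij}|\ll Ht_j/t_i$.

To prove (2) we take $E=\infty$. The linear map $B\mapsto u''Bu''^{-1}$ is unitriangular when the entries are ordered by $j-i$. So the number of matrices $B$ is $\ll\prod_{i,j\geq3}(1+Ht_j/t_i)$. Using $t_i\ll t_j$ for $3\leq i<j$, we find
$$\delta'(t)\prod_{i,j\geq3}\Big(1+H\frac{t_j}{t_i}\Big)\ll H^{m^2}\prod_{3\leq i<j}\Big(\frac1H+\frac{t_i}{t_j}\Big)\ll H^{m^2}\Big(\frac1H+\frac{t_3}{t_n}\Big).$$
Thus \eqref{eq:unfolded} is $O(H^r(H^{-1}+t_3/t_n))$. Only $O((\log H)^m)$ types occur, because $s\ll k\ll H^m$. Part (2) follows from \eqref{eq:types}.

To prove (3) we take $E=2H^m/Z$ and $S=Z^{1/(4m^3)}$. By (2) we may ignore the pairs of skewness greater than $S$. For the remaining types, the entries of $B$ in \eqref{eq:unfolded} are bounded by some $T\asymp HS$. Put $\tau=Z^{-1/2}$.

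If $|\det B|\leq\tau T^m$, then some row of $B$ is within distance $\tau^{1/m}T$ of the span of the preceding rows. There are $O(T^{m^2}(\tau^{1/m}+T^{-1}))$ such matrices $B$.

For the other matrices we use the isomorphism $q\mapsto qB^{-1}$ from $\Z^m/\Z^mB$ onto the group $\{v\in(\Q/\Z)^m:vB=0\}$. There are at most $\ell^m$ elements $v\in(\Q/\Z)^m$ of order $\ell$. For each of them, the condition $vB=0$ confines the columns of $B$ to a sublattice of index $\ell$ in $\Z^m$. If this sublattice contains the columns of one of our invertible matrices, then by (L1) it has $O(T^m/\ell)$ vectors of length $O(T)$. Hence
$$\sum_{|\det B|>\tau T^m}p_E(B)\ll\frac1{\tau T^m}\sum_{\ell\leq E}\ell^m\Big(\frac{T^m}{\ell}\Big)^m\leq\frac{E}{\tau T^m}\,T^{m^2}\ll Z^{-1/2}\,T^{m^2}.$$
Since $T^{-1}\ll Z^{-1/m}$, the two cases together give
$$\sum_Bp_E(B)\ll(HS)^{m^2}Z^{-1/(2m)}=H^{m^2}Z^{-1/(4m)}.$$
Part (3) follows from \eqref{eq:unfolded} and \eqref{eq:types}.
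\end{proof}

Next we count the pairs in a cell asymptotically. The space $V=\gamma V_0\gamma^{-1}$ depends only on the line $\R x$ and on the plane of $K$. Let $\psi(x,K)\asymp1$ be the $r$-dimensional volume of $\{A\in V:\|A\|\leq1\}$. Define
$$\Sigma(X_0,k_0)=\sum_{(x,K)\text{ in the cell}}\frac{\psi(x,K)}{X^2k^{n-1}},\qquad\Theta(X_0,k_0)=\min\Big(\frac{H^m}{k_0},\frac{Hk_0}{X_0^2}\Big).$$
By Lemma \ref{lem:upper}(1) we have $\Sigma\ll1$.

\begin{lemma}\label{lem:cell}
A cell with $\Theta\geq1$ contains $H^r\Sigma/\sqrt2+O(H^r\Theta^{-\eta})$ Jordan pairs. Only $O(H^r\Theta^{-\eta})$ of them have $X\geq Y$.
\end{lemma}
\begin{proof}
Note that $\Theta\leq H^m$. If $X\geq Y$, then $e\leq k\leq2H^m/\Theta$ by Lemma \ref{lem:ineq}. So the second claim is Lemma \ref{lem:upper}(3).

For the first claim put $S=\Theta^{1/(2m)}$. By Lemma \ref{lem:upper}, the flags of skewness greater than $S$ contribute $O(H^r\Theta^{-\eta})$ both to the number of pairs and to $H^r\Sigma$. Fix a flag of skewness at most $S$, and let $\cL=V\cap M_n(\Z)$.

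The elements of $\cL$ that vanish on $K$ form an orthogonal sum of $n$ copies of $\Z^n\cap K^\perp$. The last $m$ rows of $\gamma^{-1}$, in reverse order, are a basis of $\Z^n\cap K^\perp$ with Gram--Schmidt lengths $1/d_n,\dots,1/d_3$. We complete a basis of $\cL$ with $\gamma E_{12}\gamma^{-1}$ and $I$, where $E_{ij}$ denotes a matrix unit. The restrictions of these two matrices to the plane of $K$ are orthogonal, of norms $d_1/d_2=X^2/k$ and $\sqrt2$. These norms are therefore the last two Gram--Schmidt lengths, and
$$\covol\cL=k^n\cdot\frac{X^2}{k}\cdot\sqrt2=\sqrt2\,X^2k^{n-1}.$$
From $1/k=d_3\cdots d_n\ll(Sd_3)^m$ we get, for $i\geq3$,
$$1/d_i\ll1/d_3\ll Sk^{1/m}\ll H\Theta^{-1/(2m)}.$$
The same bound holds for $X^2/k\ll H/\Theta$ and for $\sqrt2$. So (L2) and (L3) apply to $\cL$ with $\rho\ll H\Theta^{-1/(2m)}$.

The Jordan pairs with flag $(x,K)$ correspond to the points of $\cL$ of norm at most $H$ at which the polynomial $z\det B$ does not vanish. Their number is thus
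$$\big(1+O(\Theta^{-1/(2m)})\big)\,\frac{\psi(x,K)\,H^r}{\sqrt2\,X^2k^{n-1}}.$$
Summing over the flags proves the lemma.
\end{proof}

The sum $\Sigma$ is evaluated by the following lemma, whose proof is in Section \ref{sec:flags}.

\begin{lemma}\label{lem:flags}
We have $\Sigma(X_0,k_0)=\Sigma_\infty+O\big(X_0^{-\eta}+k_0^{-\eta}+\min(X_0/k_0,k_0/X_0)^\eta\big)$, where
$$\Sigma_\infty=\frac{|S^{n-1}|\,|S^{n-2}|}{4\,\zeta(n)\,\zeta(n-1)}\,v_n\,(\log2)^2 .$$
\end{lemma}

We now add up the cells. By Lemma \ref{lem:ineq}, a Jordan pair with $X\leq Y$ lies in a cell with $\Theta\gg1$. There are $O(\log H)$ cells with $1\ll\Theta<1$, and by Lemma \ref{lem:upper}(2) they contain $O(H^r\log H)$ pairs in total.

Write $X_0=2^i$, $k_0=2^j$ and $L=\log_2H$. The cells with $\Theta\geq1$ are given by
\begin{equation}\label{eq:trapezoid}
0\leq j\leq mL,\qquad 0\leq2i\leq L+j .
\end{equation}
Their number is $\frac{m(m+2)}4L^2+O(L)=\frac{n(n-2)}4L^2+O(L)$. The error terms in Lemmata \ref{lem:cell} and \ref{lem:flags} decay geometrically with the distance of $(i,j)$ from the lines
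$$j=mL,\qquad 2i=L+j,\qquad i=0,\qquad j=0,\qquad i=j.$$
So they add up to $O(H^rL)$. We conclude that there are $O(H^r\log H)$ Jordan pairs with $X=Y$, and that the number of Jordan pairs with $X<Y$ is
$$\frac{n(n-2)}4\,L^2\cdot\frac{H^r\,\Sigma_\infty}{\sqrt2}+O(H^rL)=\frac{c_n}2\,H^r(\log H)^2+O(H^r\log H).$$
The map $(A,\lambda)\mapsto(A^T,\lambda)$ preserves the set of Jordan pairs and exchanges $X$ and $Y$. Hence there are equally many pairs with $X>Y$, and Theorem \ref{thm:main} follows. \qed

\subsection{Proof of Theorem \ref{thm:law}}
By Theorem \ref{thm:exc} and by transposition, it suffices to consider Jordan pairs with $X<Y$. Put
$$(a,b,c)=(\log X,\log Y,\log k)/\log H.$$
Lemmata \ref{lem:cell} and \ref{lem:flags} show that $(a,c)$ is asymptotically uniform on the trapezoid $0\leq c\leq m$, $0\leq2a\leq1+c$, which is \eqref{eq:trapezoid} after rescaling.

Apply Lemma \ref{lem:upper}(3) with $Z=\log H$ to each of the $O((\log H)^2)$ cells involved. It shows that all but a proportion $o(1)$ of the pairs have $e>H^m/\log H$. For these pairs Lemma \ref{lem:ineq} gives $b=a+m-c+o(1)$. The map $(a,c)\mapsto(a,a+m-c)$ preserves area and takes the trapezoid onto
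$$\{0\leq a\leq b\leq a+m,\quad a+b\leq m+1\}.$$
This is the half of the pentagon where $a\leq b$. \qed

\section{The distribution of integer flags}\label{sec:flags}
In this section we prove Lemma \ref{lem:flags}. We need a count of primitive vectors that is uniform in the lattice.

\begin{lemma}\label{lem:prim}
Let $\Lambda$ be a lattice of rank $2\leq\nu\leq n$ with $\nu$ independent vectors of length at most $\rho$, and let $T\gg\rho$. Let $\phi$ be a function on the lines in the span of $\Lambda$, with mean $\bar\phi$, whose values and Lipschitz constant are $O(1)$. Then
$$\sum_{\substack{\pm v\in\Lambda\text{ primitive}\\ T\leq|v|<2T}}\frac{\phi(\R v)}{|v|^\nu}=\frac{|S^{\nu-1}|\log2}{2\,\zeta(\nu)\covol\Lambda}\Big(\bar\phi+O\big((\rho/T)^{1/2}\big)\Big).$$
\end{lemma}
\begin{proof}
Take a reduced basis. We may assume that $\rho=|b_\nu|$. By (L2) we may omit the vectors whose last coordinate is zero. Any other vector of length less than $2T$ can lie in $\ell\Lambda$ only if $\ell\ll T/\rho$.

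For such $\ell$, consider the sum of $\phi(\R v)|v|^{-\nu}$ over all $\pm v\in\ell\Lambda$ with $T\leq|v|<2T$ and nonzero last coordinate. Comparison with the integral, and (L2) once more, show that it equals
$$\frac{|S^{\nu-1}|\log2}{2\,\ell^\nu\covol\Lambda}\big(\bar\phi+O(\ell\rho/T)\big).$$
The claim follows by M\"obius inversion, since $\sum_{\ell\ll T/\rho}\ell^{1-\nu}\rho/T$ and $\sum_{\ell\gg T/\rho}\ell^{-\nu}$ are both $O((\rho/T)^{1/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flags}]
Conjugation by $O\in O(n)$ changes the norm of a matrix by a factor $1+O(|O-I|)$. So $\psi$ is a Lipschitz function on the manifold of real flags. Its mean is $v_n$. Let $\psi_1(x)$ be the mean of $\psi$ over the planes that contain $x$, and let $\psi_2(K)$ be its mean over the lines in the plane of $K$.

Suppose first that $X_0\leq k_0$, and fix $x$. The projection of $\Z^n$ to $x^\perp$ has rank $n-1$ and covolume $1/X$, and it is generated by vectors of length at most $1$. The lattices $K\ni x$ correspond to its primitive vectors $\pm v$, with $k=X|v|$. By Lemma \ref{lem:prim}, the flags with this $x$ contribute
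$$\frac{|S^{n-2}|\log2}{2\,\zeta(n-1)}\cdot\frac{\psi_1(x)+O((X_0/k_0)^{1/2})}{X^n}$$
to $\Sigma$. We sum over $x$ by applying Lemma \ref{lem:prim} to $\Z^n$, and obtain
\begin{equation}\label{eq:regime1}
\Sigma(X_0,k_0)=\Sigma_\infty+O\big((X_0/k_0)^{1/2}+X_0^{-1/2}\big)\qquad(X_0\leq k_0).
\end{equation}

For the other case we first sum over $x$ with $K$ fixed. Put
$$\Sigma'=\frac{\pi\log2}{\zeta(2)}\sum_{k_0\leq\covol K<2k_0}\frac{\psi_2(K)}{k^n}.$$
The successive minima of $K$ satisfy $1\leq\mu_1\leq\mu_2$ and $\mu_1\mu_2\asymp k$. By Lemma \ref{lem:upper}(1), at most $O(\ell^2k_0^{n-1})$ of the lattices in the sum have $\mu_1\leq\ell$. In particular, the sum has $O(k_0^n)$ terms. Since $\mu_2\ll k_0$, Lemma \ref{lem:prim} applied to each $K$ gives
\begin{equation}\label{eq:regime2}
\Sigma(X_0,k_0)=\Sigma'+O\big((k_0/X_0)^{1/2}\big)\qquad(X_0>k_0).
\end{equation}

It remains to evaluate $\Sigma'$. Let $X_1\leq k_0$ be a power of two with $X_1\asymp k_0^{3/4}$. We compare $\Sigma'$ with $\Sigma(X_1,k_0)$. If $\mu_1>k_0^{1/3}$, then $\mu_2\ll k_0^{2/3}$, and Lemma \ref{lem:prim} applies to $K$ with relative error $O(k_0^{-1/24})$.

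There are $O(k_0^{n-1/3})$ other lattices $K$. Each has $O(X_1^2/k_0)$ primitive vectors of length less than $2X_1$: either these vectors are collinear, or (L1) applies. So these lattices contribute $O(k_0^{-1/3})$ to both sums. Hence
$$\Sigma'=\Sigma(X_1,k_0)+O(k_0^{-1/24})=\Sigma_\infty+O(k_0^{-1/24}),$$
where the last step is \eqref{eq:regime1}. Together with \eqref{eq:regime1} and \eqref{eq:regime2}, this proves the lemma.
\end{proof}

\section{Exceptional matrices}\label{sec:exc}
In this section we prove Theorems \ref{thm:exc} and \ref{thm:disc}. Recall that a matrix is \emph{cyclic} if $v,Av,\dots,A^{n-1}v$ is a basis for some vector $v$. Otherwise it is \emph{derogatory}, which means that some eigenvalue has geometric multiplicity at least two. We will repeatedly use that there are $O(H^{\ell(\ell+1)/2})$ monic integer polynomials of degree $\ell$ whose roots are all $O(H)$.

We start with an auxiliary bound for cyclic matrices. Its exponent is the one predicted in \cite{HOS}. The two propositions below, like Lemma \ref{lem:avg}, hold for all $n\geq2$.

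\begin{prop}\label{prop:cyclic}
Uniformly in $f$, there are $O(H^{n(n-1)/2+\eps})$ cyclic matrices $A\in M_n(\Z)$ with $\|A\|\leq H$ and characteristic polynomial $f$.
\end{prop}
\begin{proof}
For a cyclic $A$, the polynomial $\det(v,Av,\dots,A^{n-1}v)$ in $v$ is nonzero and has degree $n$. So it does not vanish at some $v\in\{0,\dots,n\}^n$. Choose $\gamma\in\Gamma$ whose first $j$ columns span the same space as $v,\dots,A^{j-1}v$, for every $j$. After changing the signs of columns, $M=\gamma^{-1}A\gamma$ lies in the set $\cM$ of integer matrices with characteristic polynomial $f$ and
$$M_{ij}=0\quad(i>j+1),\qquad b_j:=M_{j+1,j}>0 .$$
Conjugation by $U$ preserves this shape and the vector $b=(b_1,\dots,b_{n-1})$.

We have $d_1(\gamma)\asymp1$ and $b_jd_{j+1}/d_j\ll H$. Since $\prod d_j=1$, all the $d_j$ and $1/d_j$ are $O(H^{n^2})$. So $O((\log H)^n)$ types $t$, all with $t_1\asymp1$, cover every $\gamma$ that occurs. It suffices to bound the expression in Lemma \ref{lem:avg} for one such type. Only matrices $M$ with all $b_j\ll H^{2n^2+1}$ contribute to it.

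Let $M\in\cM$, $w\in U$ and $M'=w^{-1}Mw$. Compare the entries of $wM'=Mw$, going through the rows from the bottom up. For $2\leq i\leq j\leq n$ this gives
\begin{equation}\label{eq:tri}
M'_{ij}=b_{i-1}w_{i-1,j}+\big(\text{an integer polynomial in the rows }i,\dots,n\text{ of }w\big).
\end{equation}
So $w\mapsto(M'_{ij})_{2\leq i\leq j\leq n}$ is a bijection from $U$ to $\R^{n(n-1)/2}$, with constant Jacobian $\beta(b)=\prod_jb_j^{\,n-j}$. Therefore the $U_\Z$-conjugacy class of $M$ contributes to the expression in Lemma \ref{lem:avg} at most
$$\delta(t)\,\mathrm{vol}\{u\in U:uMu^{-1}\in\cQ\}\ll\frac{\delta(t)}{\beta(b)}\prod_{2\leq i\leq j\leq n}H\frac{t_j}{t_i}\asymp\frac{H^{n(n-1)/2}\,t_1^n}{\beta(b)}\asymp\frac{H^{n(n-1)/2}}{\beta(b)} .$$

We now count the classes with a given $b$. By \eqref{eq:tri}, each has a representative with $0\leq M_{ij}<b_{i-1}$ for $2\leq i\leq j\leq n$. Its first row is determined by the other rows and $f$, because the cofactors of the first row of $\xi I-M$ are polynomials in $\xi$ of the distinct degrees $n-1,\dots,0$.

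We choose the other rows from the bottom up. If a prime $p$ divides $b_j$, then $M$ is block triangular modulo $p$. The characteristic polynomial of its lower right block of size $n-j$ then divides $f$ modulo $p$. So the trace of this block has at most $2^n$ possible values modulo $p$. Once the lower rows are chosen, the same is true of $M_{j+1,j+1}$. Hence the number of classes is at most
$$\beta(b)\prod_{j=1}^{n-1}\ \prod_{p\mid b_j}\frac{2^n}{p}.$$
It remains to sum over $b$. For every $T\geq1$,
$$\sum_{\ell\leq T}\ \prod_{p\mid\ell}\frac{2^n}p\ \leq\ T^\eps\prod_p\Big(1+\frac{2^n}p\sum_{i\geq1}p^{-i\eps}\Big)\ \ll\ T^\eps .$$
Taking $T\asymp H^{2n^2+1}$ and renaming $\eps$ completes the proof.
\end{proof}

For derogatory matrices we use a theorem of Katznelson \cite{Kat}: for $1\leq\ell<n$ there are $O(H^{n\ell}\log H)$ integer $n\times n$ matrices of rank $\ell$ and norm at most $H$.

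\begin{prop}\label{prop:derog}
There are $O(H^{(n-1)^2+\eps})$ derogatory matrices $A\in M_n(\Z)$ with $\|A\|\leq H$.
\end{prop}
\begin{proof}
We use induction on $n$. Let $\theta$ be an eigenvalue such that $A-\theta I$ has rank at most $n-2$. If $\theta\in\Z$, there are $O(H)$ choices of $\theta$ and, by Katznelson's theorem, $O(H^{n(n-2)}\log H)$ choices of $A-\theta I$. This is acceptable. So suppose that $\theta$ has degree $\ell\geq2$ over $\Q$. Then $n\geq2\ell\geq4$.

Let $v$ and $w$ be a right and a left eigenvector for $\theta$. If $v_iw_i=0$ for all $i$, choose $i,j$ with $v_i\neq0$ and $w_j\neq0$, and conjugate $A$ by $I+E_{ji}$. The new eigenvectors satisfy $v_jw_j\neq0$. So, after conjugating by one of finitely many elements of $\Gamma$, we may assume that $v_nw_n\neq0$. Write
$$A=\begin{pmatrix}B&b\\c^T&a\end{pmatrix},\qquad B\in M_{n-1}(\Z).$$
The last column of $A-\theta I$ is a combination of the other columns, and the last row is a combination of the other rows. This has three consequences.
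\begin{itemize}
\item $B-\theta I$ has the same rank as $A-\theta I$, so $\theta$ is an eigenvalue of $B$.
\item $b$ lies in the column space of $B-\theta I$, and $c^T$ lies in its row space.
\item $a=\theta+c^Th$ for any $h$ with $(B-\theta I)h=b$, so $a$ is determined by $B,\theta,b,c$.
\end{itemize}
Since $b$ is rational, it lies in the column space of $B-\theta'I$ for each of the $\ell$ conjugates $\theta'$ of $\theta$. It is thus annihilated by $\ell$ independent left eigenvectors of $B$. The same argument applies to $c$. So, given $B$, there are $O(H^{2(n-1-\ell)})$ choices of $(\theta,b,c,a)$.

By induction there are $O(H^{(n-2)^2+\eps})$ derogatory matrices $B$. They give the exponent
$$(n-2)^2+2(n-3)<(n-1)^2.$$
In the remaining case $B$ is cyclic, and its characteristic polynomial has a factor of degree $\ell$. There are $O(H^{n(n-1)/2-\ell(n-1-\ell)})$ such polynomials. By Proposition \ref{prop:cyclic} there are $O(H^{(n-1)^2-\ell(n-1-\ell)+\eps})$ such matrices $B$. They give the exponent
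$$(n-1)^2-(\ell-2)(n-1-\ell)\leq(n-1)^2 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exc}]
By Proposition \ref{prop:derog} we only have to count cyclic exceptional matrices. Since
$$\frac{n(n-1)}2+\frac{(n-1)(n-2)}2=(n-1)^2,$$
Proposition \ref{prop:cyclic} reduces the claim to showing that they have $O(H^{(n-1)(n-2)/2})$ different characteristic polynomials $f$.

If $f$ has only one repeated root, then this root is an integer of multiplicity at least three. The number of such $f$ is $O(H^{1+(n-2)(n-3)/2})$, which is acceptable for $n\geq3$.

Otherwise $f=g^2h$ with monic integer polynomials $g,h$ and $2\leq\ell=\deg g\leq n/2$. The number of such $f$ is $O(H^{\varphi(\ell)})$, where
$$\varphi(\ell)=\frac{\ell(\ell+1)}2+\frac{(n-2\ell)(n-2\ell+1)}2 .$$
The function $\varphi$ is convex. For $n\geq4$, both $\varphi(2)=(n^2-7n+18)/2$ and $\varphi(n/2)=n(n+2)/8$ are at most $(n-1)(n-2)/2$. This proves the theorem.
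\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
The case $D=0$ follows from Theorem \ref{thm:main}. If $D\neq0$, every matrix to be counted is cyclic. Its characteristic polynomial $\xi^n+a_1\xi^{n-1}+\dots+a_n$ satisfies $|a_i|\leq T^i$ for some $T\asymp H$.

We use the following bound of Browning and Heath-Brown \cite[Theorem 1]{BHB}. Let $F$ be an absolutely irreducible integer polynomial in two variables, and let $T_1,T_2\geq2$. Let $T_*$ be the largest value at $(T_1,T_2)$ of a monomial that occurs in $F$. Then the number of integer zeros of $F$ in $[-T_1,T_1]\times[-T_2,T_2]$ is
$$\ll(T_1T_2)^\eps\exp\Big(\frac{\log T_1\,\log T_2}{\log T_*}\Big),$$
with a constant that depends only on $\eps$ and $\deg F$.

Fix $a_1,\dots,a_{n-2}$, for which there are $O(H^{(n-1)(n-2)/2})$ choices. Let $F(a_{n-1},a_n)$ be the discriminant minus $D$. Give $a_{n-1}$ and $a_n$ the weights $n-1$ and $n$. The part of $F$ of highest weight is the discriminant of $\xi^n+a_{n-1}\xi+a_n$, namely
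$$\pm n^na_n^{n-1}\pm(n-1)^{n-1}a_{n-1}^n.$$
It is absolutely irreducible because $n$ and $n-1$ are coprime, and hence so is $F$. With $T_1=T^{n-1}$ and $T_2=T^n$ we have $T_*=T^{n(n-1)}$, so there are $O(H^{1+\eps})$ choices of $(a_{n-1},a_n)$. Proposition \ref{prop:cyclic} now gives the exponent
$$\frac{(n-1)(n-2)}2+1+\frac{n(n-1)}2=n^2-2n+2,$$
up to $\eps$, as claimed.
\end{proof}

\end{document}
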